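# Binary codes that exceed the Gilbert–Varshamov bound by a superlinear factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jiang and Vardy showed in 2004 that binary codes of length $n$ and fixed relative distance can be larger than the Gilbert–Varshamov bound by a factor of order $n$. We improve this factor to $n^{4/3}$ for all lengths, and to $n^{3/2}/\sqrt{\log n}$ for infinitely many lengths. Our codes are unions of cosets of a random linear code that is invariant under a Frobenius group. The proof rests on a fourth-moment estimate for the weight distributions of these cosets, which we derive from a stability theorem for the information-set bound.

## 1. Introduction

Let $A(n,d)$ be the largest size of a binary code of length $n$ and minimum distance at least $d$. The Gilbert–Varshamov bound [Gil, Var] states that
$$A(n,d)\ \ge\ \mathrm{GV}(n,d):=2^n\Big/\sum_{i<d}\binom ni .$$
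How far this can be improved when $d/n$ is a constant in $(0,\frac12)$ is a central question of coding theory. It is also the question with which Linial and Mosheiff [LM] open their study of the moments of the weight distribution of random linear codes.

**Previous results.** The best known lower bound is
$$A(n,d)\ge c\,n\,\mathrm{GV}(n,d).$$
It is due to Jiang and Vardy [JV] and was extended by Vu and Wu [VW]. Later work reached the same factor with linear codes.

- Gaborit and Zémor [GZ] obtained the factor $n$ at rate $\frac12$, using double circulant codes.
- Hao, Huang, Livshyts and Tikhomirov [HHLT] obtained $\sqrt n$ at all rates, by a moment method influenced by [LM].
- Yuan and Zhu [YZ] and Saglam [Sag] recently obtained $n$ at all rates.

For Euclidean sphere packings, the corresponding linear factor has been surpassed [Ven, CJMS, Kla]. For binary codes, to our knowledge, no factor growing faster than $n$ was known at any fixed relative distance in $(0,\frac12)$, even along a subsequence of lengths.

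**Theorem 1.**

**(a)** For every $\delta_0>0$ there is $c>0$ such that, whenever $\delta_0\le d/n\le\frac12-\delta_0$,
$$A(n,d)\ \ge\ c\,n^{4/3}\,\mathrm{GV}(n,d).$$

**(b)** For every $\delta_*\in(0,\frac12)$ there are $c>0$ and infinitely many pairs $(n,d)$ with $d=\delta_*n+O(\sqrt n)$ such that
$$A(n,d)\ \ge\ c\,\frac{n^{3/2}}{\sqrt{\log n}}\,\mathrm{GV}(n,d).$$

The codes are in general nonlinear. Like all the results on codes above, Theorem 1 does not change the asymptotic rate.

**The idea.** Call a word *light* if its weight is at most $d$. Let a group $G$ permute the coordinates, and let $C$ be a random $G$-invariant linear code of size about $\varepsilon|G|\cdot\mathrm{GV}$. If a vector $v$ is fixed by $G$, then the light words of $v+C$ come in orbits, typically of size $|G|$. So $v+C$ contains a light word with probability only $O(\varepsilon)$. For $v=0$, this is the mechanism of [GZ] and [Ven].

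Now take a $b$-dimensional space of fixed vectors, and join $v$ to $v'$ if $v+v'+C$ contains a light word. If this graph is pseudorandom, it has an independent set of size about $b/\varepsilon$. The corresponding cosets form a code of size about $b|G|\cdot\mathrm{GV}$.

If $G$ acts freely then $b|G|\le n$, and nothing is gained. We therefore let a small constant fraction of the coordinates have stabilizers of order about $\sqrt{|G|}$. Then $b|G|$ has order $n\sqrt{|G|}$.

The difficulty is to show that so symmetric a code still behaves randomly. Following [LM], we group tuples of words by the span of their columns. We prove that a tuple of light words is very unlikely to occur unless all its linear relations come from the group action.

**Notation.** Logarithms are binary, $h$ is the binary entropy function, $\operatorname{Ent}$ is Shannon entropy, and $|x|$ is Hamming weight. Fix $\delta_0>0$. For $\delta\in[\delta_0,\frac12-\delta_0]$ put
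$$R=1-h(\delta),\qquad z=\frac{\delta}{1-\delta},\qquad \lambda=-\log z .$$
Then
$$h(\delta)=\log(1+z)+\lambda\delta. \tag{1}$$

## 2. Stability of the information-set bound

For subspaces of a binary vector space we use the metric
$$\operatorname{dist}(U,W)=\dim U+\dim W-2\dim(U\cap W).$$
An *information set* of a code $W\le\mathbb F_2^\Omega$ is a set $B\subseteq\Omega$ such that the restriction $W\to\mathbb F_2^B$ is bijective.

A *partition code* is the span of the indicator vectors of pairwise disjoint nonempty sets, called its *blocks*. The blocks need not cover $\Omega$. Equivalently, a partition code is a subspace closed under coordinatewise products. Let $\Delta(W)$ be the distance from $W$ to the nearest partition code.

If each coordinate of a random element of $W$ equals $1$ with probability $\delta$, then its entropy is at most $h(\delta)\dim W$, as one sees by restricting to an information set. This is the usual tool for counting light words in group codes; see [BM]. We show that it is nearly tight only close to partition codes.

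**Lemma 2.** There are $c_1,\kappa_1>0$, depending only on $\delta_0$, with the following property. Let $B$ be an information set of $W\le\mathbb F_2^\Omega$. Let $\xi$ be a random element of $W$ with $\delta_e:=\Pr(\xi_e=1)\le\delta+\kappa_1$ for all $e\in\Omega$. Then
$$\operatorname{Ent}(\xi)\le h(\delta)\dim W+\lambda\sum_{e\in B}(\delta_e-\delta)-c_1\Delta(W).$$

*Proof.* On $W$, each coordinate $x_e$ is a linear form in $x_B$. Let $f_e\in\mathbb F_2^B$ be its coefficient vector. Choose $S\subseteq\Omega$ and disjoint $I,J\subseteq B$, all of the same size $j$, such that both matrices $(f_e|_I)_{e\in S}$ and $(f_e|_J)_{e\in S}$ are invertible. Take $j\ge0$ as large as possible.

*Step 1: $\Delta(W)\le4j$.* Put $B'=B\setminus(I\cup J)$ and $Y=\operatorname{span}\{f_e|_{B'}:e\in S\}$. We claim that every $f_e|_{B'}$ is within Hamming distance $1$ of $Y$.

Suppose this fails for some $e$. Add rows indexed by $S$ to $f_e$ to obtain a vector $f'$ vanishing on $I$, and likewise a vector $f''$ vanishing on $J$. Each has at least two nonzero entries in $B'$. So there are distinct $i',i''\in B'$ with $f'(i')=f''(i'')=1$. Then $S\cup\{e\}$, $I\cup\{i'\}$, $J\cup\{i''\}$ contradict maximality.

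Hence we may choose $\pi(e)\in B'\cup\{*\}$ such that $f_e|_{B'}$ is congruent modulo $Y$ to the unit vector at $\pi(e)$, or to $0$ if $\pi(e)=*$. Take $\pi(e)=e$ for $e\in B'$. The sets $\pi^{-1}(i)$, for $i\in B'$, are the blocks of a partition code of dimension $\dim W-2j$. This code contains
$$\{x\in W:\ x_{I\cup J}=0,\ x_{B'}\perp Y\},$$
which has dimension at least $\dim W-3j$. So its distance from $W$ is at most $4j$.

*Step 2: the entropy deficit is at least a constant times $j$.* Let $\zeta\in W$ be the random word whose coordinates in $B$ are independent Bernoulli$(\delta)$ variables. By (1), the relative entropy is
$$\mathrm{KL}(\xi\|\zeta)=h(\delta)\dim W+\lambda\sum_{e\in B}(\delta_e-\delta)-\operatorname{Ent}(\xi).$$

Generate $\zeta_B$ by putting each element of $B$ into a set $Z$ independently with probability $2\delta$, and then choosing a uniform vector supported in $Z$. Given $Z$, the vector $\zeta_S$ is uniform on a subspace. Its dimension $\rho$ is the rank of the columns indexed by $Z$ in the matrix $(f_e)_{e\in S}$.

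The columns in $Z\cap I$ are independent. They can be completed to a basis by columns in $J$, each of which lies in $Z$ independently with probability $2\delta$. So $\rho$ stochastically dominates a binomial variable with parameters $j$ and $1-(1-2\delta)^2=2\tilde\delta$, where $\tilde\delta=2\delta(1-\delta)$.

Given $Z$, some $\rho$ coordinates of $\zeta_S$ are independent and uniform. Hence, for $\alpha>0$,
$$\mathbb E\,2^{-\alpha|\zeta_S|}\le\mathbb E\Big(\frac{1+2^{-\alpha}}2\Big)^{\rho}\le(1-\tilde\delta+\tilde\delta\,2^{-\alpha})^j .$$
The variational inequality for relative entropy now gives
$$\mathrm{KL}(\xi\|\zeta)\ge-\alpha\,\mathbb E|\xi_S|-\log\mathbb E\,2^{-\alpha|\zeta_S|}\ge j\big(\alpha(\tilde\delta-\delta-\kappa_1)-O(\alpha^2)\big).$$
The difference $\tilde\delta-\delta=\delta(1-2\delta)$ is bounded away from $0$. For small $\kappa_1$ and $\alpha$, the right side is therefore at least $4c_1j$ for some $c_1>0$. Step 1 completes the proof. ∎

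**Lemma 3.** Suppose a group $\Gamma$ of permutations of $\Omega$ preserves $W$. Then there is a partition code within distance $13\Delta(W)$ of $W$ whose family of blocks is $\Gamma$-invariant.

*Proof.* Let $U$ be a nearest partition code, with family of blocks $\mathcal B$, and write $\Delta=\Delta(W)$. For $g\in\Gamma$ we have $\operatorname{dist}(U,gU)\le2\Delta$. So the partition code $U\cap gU$ has at least $|\mathcal B|-\Delta$ blocks.

Each of these is a union of blocks of $U$, and at most $\Delta$ of them contain more than one block of $U$. The same holds for $gU$. Thus $|\mathcal B\cap g\mathcal B|\ge|\mathcal B|-3\Delta$, that is, $|\mathcal B\,\triangle\, g\mathcal B|\le6\Delta$.

Let $\mathcal B^*$ consist of the sets that belong to $g\mathcal B$ for more than half of all $g\in\Gamma$. This family is invariant. Any two of its members lie in a common $g\mathcal B$, so they are disjoint. Each member of $\mathcal B\triangle\mathcal B^*$ lies in $\mathcal B\triangle g\mathcal B$ for at least half of all $g$, so $|\mathcal B\triangle\mathcal B^*|\le12\Delta$. The code with blocks $\mathcal B^*$ is therefore within distance $12\Delta$ of $U$. ∎

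## 3. The random code

### 3.1 The group

Let $s=2s'$, where $s'$ is a large fixed odd prime. Call a prime $p$ *admissible* if $p\equiv3\pmod 8$, $p\equiv1\pmod{s'}$, and $2$ is not an $s'$-th power modulo $p$.

Admissible primes have positive density among the primes. Indeed, $X^{s'}-2$ has prime degree and no root in the abelian field $\mathbb Q(\zeta_{8s'})$, so it is irreducible there. Hence $\mathbb Q(\zeta_{8s'},2^{1/s'})$ has an automorphism with
$$\zeta_8\mapsto\zeta_8^3,\qquad \zeta_{s'}\mapsto\zeta_{s'},\qquad 2^{1/s'}\mapsto\zeta_{s'}2^{1/s'}.$$
Primes with this Frobenius class are admissible, and they have positive natural density by Chebotarev's theorem. In particular, $[x,2x]$ contains an admissible prime for all large $x$.

For admissible $p$, the integer $\ell=(p-1)/s$ is odd. Let $H\le\mathbb F_p^*$ be the subgroup of order $\ell$. Since $2$ is neither a square nor an $s'$-th power, $2$ and $H$ together generate $\mathbb F_p^*$. Let
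$$G=\{x\mapsto\alpha x+\beta:\ \alpha\in H,\ \beta\in\mathbb F_p\},\qquad |G|=p\ell,$$
and let $N$ be the normal subgroup of translations.

A subgroup $K\le G$ either contains $N$ or meets it trivially. In the second case we call $K$ *small*. A small subgroup is cyclic, of order dividing $\ell$. If it is nontrivial, it fixes one point of $\mathbb F_p$ and acts freely on the others.

### 3.2 Modules

All dimensions are over $\mathbb F_2$ unless indicated otherwise. Since $|G|$ is odd, all $\mathbb F_2[G]$-modules are semisimple. Let $G$ act on itself by left multiplication, and define:

- $P\le\mathbb F_2^{\mathbb F_p}$, the space of words of even weight;
- $Q\le\mathbb F_2^G$, the space of words of even weight on every coset of $N$.

In both cases the $N$-fixed words form a complementary submodule. For small $K$ we have $\dim P^K=(p-1)/|K|$.

The module $P$ is simple. Indeed, over $\overline{\mathbb F}_2$ it contains each nontrivial character of $N$ once. The characters occurring in a submodule form a subset of $\mathbb F_p^*$ closed under multiplication by $2$ and by $H$.

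Thus $F=\operatorname{End}_G(P)$ is a finite field. By Frobenius reciprocity, $\dim F=\dim P^H=s$. So $P$ occurs $\dim_FP=\ell$ times in the regular module. These copies lie in $Q$, and comparing dimensions gives
$$Q\cong P^\ell .$$

### 3.3 Parameters

We choose constants in the following order: $\kappa>0$ small, $s$ large, $c_0>0$ small, and $C_0$ large. Each depends only on $\delta_0$ and the previous ones. Then $p$ is a sufficiently large admissible prime, and $o(\cdot)$ refers to $p\to\infty$.

Let $a,b,d,k,r$ be integers, and put
$$\nu=a\ell+b,\qquad n=p\nu,\qquad \delta=\frac dn,\qquad \varepsilon=\frac{2^{k-Rn}}{|G|\sqrt n}.$$
Assume that $p-1$ divides $k$ and that
$$\tfrac12\kappa a\ell\le b\le\kappa a\ell,\qquad n\le p^4,\qquad \delta_0\le\delta\le\tfrac12-\delta_0,\qquad 0\le r<p, \tag{2}$$
$$\varepsilon\le c_02^{-r},\qquad a\ge C_0\log(n/\varepsilon). \tag{3}$$
These conditions imply
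$$Rn-a\le k\le Rn+2\log n,\qquad \log n\le a=o(b). \tag{4}$$

**Proposition 4.** Under these assumptions,
$$A(n+r,d)\ge c\,np\,\mathrm{GV}(n+r,d),$$
where $c>0$ depends only on $\delta_0$.

The $r$ extra coordinates serve only to reach all lengths. They first appear in Section 6.

### 3.4 The ensemble

The $n$ coordinates consist of $a$ copies of $G$, the *long orbits*, and $b$ copies of $\mathbb F_p$, the *short orbits*. Let $V=\mathbb F_2^n$ be the resulting $G$-module.

The fixed space $V^G$ consists of the words that are constant on each orbit. We write its elements as $(u,w)\in\mathbb F_2^a\times\mathbb F_2^b$.

Let $V_0$ be the space of words of even weight on each of the $\nu$ orbits of $N$. For $v\in V^G$, the coset $v+V_0$ consists of the words with prescribed parities on the $N$-orbits. Fix an isomorphism
$$V_0=Q^a\oplus P^b\cong P^\nu .$$
Put $m=\nu-k/(p-1)$, which lies between $0$ and $\nu$ by (4). Choose a uniformly random matrix $M\in F^{m\times\nu}$, and let
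$$C=\{y\in P^\nu:\ My=0\}\le V_0 .$$
This is a $G$-invariant binary linear code of dimension at least $k$.

### 3.5 Types

Let $1\le t\le4$. View a tuple $y=(y_1,\dots,y_t)\in V_0^t$ as a $t\times\nu$ matrix with entries in $P$. Its *type* is the $F$-span $T\le P^t$ of its columns. Each row of $M$ produces a uniform element of $T$, so
$$\Pr(y_1,\dots,y_t\in C)=|T|^{-m}. \tag{5}$$

For a module $U\cong P^j$, let $T(U)$ be the set of $y\in U^t$ such that $(\varphi y_1,\dots,\varphi y_t)\in T$ for every $\varphi\in\operatorname{Hom}_G(U,P)$. Any isomorphism $U\cong P^j$ identifies $T(U)$ with $T^j$.

A *pattern* $\Pi$ consists of:

- pairwise disjoint nonempty *classes* $J\subseteq[t]$;
- for each class $J$, a *leader* $i_J\in J$ and a small subgroup $K_J$;
- for each non-leader $i$ in a class, an element $g_i\in G$.

For a $G$-module $U$, let $\Pi(U)\le U^t$ be defined by
$$y_{i_J}\in U^{K_J},\qquad y_i=g_i\,y_{i_J}\ \ (i\in J\setminus\{i_J\}),\qquad y_i=0\ \ (i\text{ in no class}).$$
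Call a type *standard* if it equals $\Pi(P)$ for some pattern $\Pi$. There are $O(|G|^4)$ standard types. If $T=\Pi(P)$, then $T(Q)=\Pi(Q)$. For $t=1$, the standard types are $0$ and the spaces $P^K$ with $K$ small.

Let $D(T)$ be the distance from $T$ to the nearest standard type. It is a multiple of $s$, since types are $F$-subspaces. Write $\mathbf 1$ for the $t$-dimensional space of tuples of constant functions, and put
$$W_T=T(Q)\oplus\mathbf 1\ \le\ \mathbb F_2^{[t]\times G}.$$

**Lemma 5.** $\Delta(W_T)\ge\ell D(T)/13$.

*Proof.* Right translations are $G$-automorphisms of $Q$, so they preserve $W_T$. By Lemma 3, there is a partition code $U$ with $\operatorname{dist}(W_T,U)\le13\Delta(W_T)$ whose blocks are permuted by right translations.

Consider one orbit of blocks. It covers $J\times G$ for some $J\subseteq[t]$. Choose $i_J\in J$, and let $K_J$ be the stabilizer of the block containing $(i_J,1)$. Distinct translates of this block are disjoint. So for each $i\in J$ it meets $\{i\}\times G$ in a single coset $g_iK_J$, with $g_{i_J}=1$.

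A tuple $y$ is constant on all translates of this block exactly when $y_{i_J}$ is $K_J$-fixed and $y_i=g_iy_{i_J}$ for $i\in J$. Hence $U=\Pi(\mathbb F_2^G)$, where $\Pi$ is a pattern except that some $K_J$ may contain $N$. Deleting those classes does not change $\Pi(P)$ or $\Pi(Q)$, because $P^N=0$. So $\Pi(P)$ is standard.

Both $W_T$ and $U$ split along the decomposition of $\mathbb F_2^G$ into $Q$ and the $N$-fixed words. Therefore
$$\operatorname{dist}(W_T,U)\ge\operatorname{dist}(T(Q),\Pi(Q))=\ell\operatorname{dist}(T,\Pi(P))\ge\ell D(T).\qquad∎$$

## 4. Nonstandard tuples are rare

Write each $x\in V_0\oplus V^G$ as $x=y+v$. The type of a tuple of such words is defined to be the type of the corresponding tuple of $y$'s.

**Lemma 6.** For $t\le4$, the expected number of $t$-tuples of light words in $C\oplus V^G$ that have nonstandard type is at most $2^{-a\ell}$.

*Proof.* Fix a type $T$ with $\tau=\dim T$ and $D=D(T)\ge s\ge4$. Let $\Pi(P)$ be a nearest standard type, and put $q_J=|K_J|$. Let $\mathcal T$ be the set of tuples of light words in $V_0\oplus V^G$ that have type $T$. We may assume that $\mathcal T$ is nonempty.

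Choose $x\in\mathcal T$ uniformly. Let $\xi\in W_T$ be its restriction to a uniformly random long orbit, followed by a uniformly random right translation. Let $\eta\in T\oplus\mathbf 1$ be its restriction to a uniformly random short orbit. By subadditivity and concavity of entropy,
$$\log|\mathcal T|\le a\operatorname{Ent}(\xi)+b\operatorname{Ent}(\eta). \tag{6}$$

Let $\delta_i$ and $\delta_i'$ be the expected relative weights of $x_i$ on the long and the short orbits, respectively. Each coordinate of $\xi$ in $\{i\}\times G$ equals $1$ with probability $\delta_i$. Since $x_i$ is light,
$$\delta_i-\delta\ \le\ \gamma_i:=\frac{b}{a\ell}(\delta-\delta_i'),\qquad |\gamma_i|\le\kappa .$$

The $N$-fixed tuples form a space of dimension $t\ell$ on a long orbit and of dimension $t$ on a short orbit. As $t\le D$, it follows that
$$\operatorname{dist}\big(W_T,\Pi(\mathbb F_2^G)\big)\le2\ell D,\qquad \operatorname{dist}\big(T\oplus\mathbf 1,\Pi(\mathbb F_2^{\mathbb F_p})\big)\le2D. \tag{7}$$

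*Long orbits.* The code $\Pi(\mathbb F_2^G)$ has an information set $B_0$ consisting of $p\ell/q_J$ coordinates in $\{i_J\}\times G$ for each class $J$. The restriction of $W_T$ to $B_0$ has rank at least $\dim(W_T\cap\Pi(\mathbb F_2^G))$. So, by (7), $W_T$ has an information set $B$ with $|B\triangle B_0|\le2\ell D$. Take $\kappa\le\kappa_1$. Lemmas 2 and 5 give
$$\operatorname{Ent}(\xi)\le h(\delta)\ell\tau+4+\lambda\sum_J\frac{p\ell}{q_J}\gamma_{i_J}+2\lambda\kappa\ell D-\frac{c_1}{13}\ell D. \tag{8}$$

*Short orbits.* By (7), $\eta$ lies in one of at most $2^{2D}$ cosets of $\Pi(\mathbb F_2^{\mathbb F_p})$. Within such a coset, a tuple is determined by its leaders, and leader $i_J$ ranges over a coset of the space of $K_J$-fixed words.

Put $\omega(x)=\sum_J|x_{i_J}|/q_J$. The sum of $z^{\omega(x)}$ over a coset factors over the orbits of the groups $K_J$. We have $z^\alpha+z^{1-\alpha}\le1+z$ for $0\le\alpha\le1$, so this sum is at most
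$$\prod_J2(1+z)^{p/q_J}.$$
Any random variable $\eta'$ on a finite set satisfies Gibbs' inequality
$$\operatorname{Ent}(\eta')\le\log\sum_xz^{\omega(x)}+\lambda\,\mathbb E\,\omega(\eta').$$
Apply it conditionally on the coset and use (1):
$$\operatorname{Ent}(\eta)\le2D+4+\sum_J\frac p{q_J}\big(h(\delta)+\lambda(\delta'_{i_J}-\delta)\big).$$
Also $\sum_Jp/q_J\le\dim\Pi(P)+4\le\tau+2D$. Hence
$$\operatorname{Ent}(\eta)\le h(\delta)\tau+\lambda\sum_J\frac p{q_J}(\delta'_{i_J}-\delta)+5D. \tag{9}$$

*Combining the bounds.* Insert (8) and (9) into (6). The two sums over $J$ cancel exactly, by the definition of $\gamma_i$. We obtain
$$\log|\mathcal T|\le h(\delta)\nu\tau+4a+\Big((2\lambda+5)\kappa-\frac{c_1}{13}\Big)a\ell D .$$
On the other hand, (4) and $\tau\le4(p-1)$ give
$$m\tau\ge h(\delta)\nu\tau-4(\nu+2\log n)\ge h(\delta)\nu\tau-16a\ell .$$
By (5), the expected number of tuples from $\mathcal T$ in $C\oplus V^G$ is $|\mathcal T|2^{-m\tau}$. Its logarithm is at most
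$$a\ell D\Big(\frac{20}s+(2\lambda+5)\kappa-\frac{c_1}{13}\Big)\le-\frac{c_1}{26}\,a\ell D,$$
provided $\kappa$ is small and $s$ is large.

*Summing over types.* A type at distance $D$ from a given one is reached in $D/s$ steps. Each step passes to an $F$-hyperplane or adjoins one vector, so it has at most $2|P^t|\le2^{5s\ell}$ possibilities. The total expectation is therefore at most
$$O(|G|^4)\sum_{D\ge s}2^{5\ell D-c_1a\ell D/26}.$$
For large $s$ and $p$, this is at most $2^{-a\ell}$. ∎

## 5. Light words in the fixed cosets

### 5.1 The first moment

**Lemma 7.** There are $C_2\ge1$ and $c_2>0$, depending only on $\delta_0$ and $\kappa$, with the following property. For every $v\in V^G$ and $0\le j\le r$, the expected number of $G$-orbits of words $y+v$ with $y\in C\setminus\{0\}$ and $|y+v|\le d-j$ is at most
$$C_2\,\varepsilon z^j+2^{-c_2a}.$$

*Proof.* Lemma 6 handles nonstandard $y$. It remains to treat the types $P^K$ with $K$ small. Put $q=|K|$. A word of type $P^K$ lies in $V_0^K$, and it belongs to $C$ with probability $2^{-m(p-1)/q}$. Note that
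$$-m(p-1)=k-n+\nu. \tag{10}$$

*The case $q=1$.* The number of words of weight $i$ in $v+V_0$ is the coefficient of $X^i$ in a product of $\nu$ factors of the form
$$\tfrac12\big((1+X)^p\pm(1-X)^p\big).$$
We apply Cauchy's formula on the circle $X=ze^{\mathrm i\phi}$. The modulus of the product is unchanged by $X\mapsto-X$, so we may take $|\phi|\le\pi/2$. For a small $c=c(\delta_0)>0$ we then have
$$|1+X|\le(1+z)e^{-c\phi^2},\qquad |1-X|\le\sqrt{1+z^2}\le(1+z)e^{-4c}.$$
So each factor has modulus at most $\frac12(1+z)^pe^{-cp\phi^2}(1+e^{-cp})$. Since $\nu\le p^3$, the coefficient of $X^i$ is
$$O\big(2^{-\nu}(1+z)^nz^{-i}/\sqrt n\big).$$
Sum over $i\le d-j$ and use (1) and (10). The expected number of words is
$$O(2^{k-Rn}z^j/\sqrt n)=O(|G|\,\varepsilon z^j).$$
An element of $G$ that fixes a word of type $P$ fixes all of $P$, and so it is the identity. These words therefore come in orbits of size $|G|$, and the expected number of orbits is $O(\varepsilon z^j)$.

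*The case $q>1$.* Bound the indicator of lightness by $z^{(|x|-d)/q}$, and sum over $x\in v+V_0^K$. Put $\theta=(1-z)/(1+z)<1$.

The group $K$ permutes freely the $a\ell$ orbits of $N$ inside the long orbits. These contribute $a\ell/q$ factors, each at most $\frac12(1+z)^p(1+\theta^p)$.

On a short orbit, $K$ has one fixed point and $(p-1)/q\ge s$ orbits of odd size $q$. So a short orbit contributes
$$\tfrac12\Big((1+z)^{\frac{p-1}q}(1+z^{1/q})\pm(1-z)^{\frac{p-1}q}(1-z^{1/q})\Big)\le Z_q\,(1+\lambda\theta^s/q),$$
where
$$Z_q=\tfrac12(1+z)^{(p-1)/q}(1+z^{1/q}).$$
The expected number of words is thus at most $\mathcal M_q(1+\lambda\theta^s/q)^b$, where
$$\mathcal M_q=2^{-m(p-1)/q}\,z^{-d/q}\,\Big(\tfrac12(1+z)^p(1+\theta^p)\Big)^{a\ell/q}Z_q^{\,b}.$$
By (1) and (10), for every $q\ge1$,
$$q\log\mathcal M_q=k-Rn+b\Big(q\log\frac{1+z^{1/q}}2-\log\frac{1+z}2\Big)+o(1). \tag{11}$$

For $q\ge2$, monotonicity of power means shows that the expression in parentheses is at most its value at $q=2$. That value is at most $-c$ for some $c=c(\delta_0)>0$. Take $s$ so large that $2\lambda\theta^s\le c/4$. By (4) and $q\le\ell$, the expected number of words is at most
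$$2^{-cb/(2q)}\le2^{-c\kappa a/4}.$$
There are at most $|G|\le2^{a/C_0}$ small subgroups. Summing over them, with $C_0$ large, completes the proof. ∎

### 5.2 The fourth moment

Call $u\in\mathbb F_2^a$ *heavy* if $|u|\cdot|G|>d$. For heavy $u$ and $0\le j\le r$, define a random function on $\mathbb F_2^b$ by
$$\beta_{u,j}(w)=\#\{G\text{-orbits of words of weight}\le d-j\text{ in }(u,w)+C\}.$$
The word $(u,w)$ itself is not light, so Lemma 7 bounds $\mathbb E\beta_{u,j}(w)$ for every $w$. Put
$$f_{u,j}=\beta_{u,j}-\mathbb E\beta_{u,j}.$$
We use the Fourier transform $\hat f(\chi)=2^{-b}\sum_wf(w)(-1)^{\chi\cdot w}$.

**Lemma 8.** With probability $1-o(1)$, we have $|\hat f_{u,j}(\chi)|\le2^{-b/10}$ for all heavy $u$, all $0\le j\le r$ and all $\chi$.

*Proof.* Fix $u$ and $j$. For $y\in V_0$, let $\mu(y)$ be the number of $w$ for which $y+(u,w)$ is light. This function is $G$-invariant. We first show that
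$$\Sigma:=\sum_{y\ne0\text{ of standard type}}\Pr(y\in C)\,\mu(y)^4\le2^{1.1b}. \tag{12}$$

For $y$ of type $P^K$, with $q=|K|\ge1$, use the bound
$$\mu(y)^4\le\Big(\sum_wz^{(|y+(u,w)|-d)/(4q)}\Big)^4$$
and sum over $y\in V_0^K$. The sum factors over the orbits. The long orbits contribute as in Lemma 7. Each short orbit contributes
$$\sum_{x\in P^K}\big(z^{|x|/(4q)}+z^{(p-|x|)/(4q)}\big)^4 .$$

Expand the fourth power. The two pure terms together give the sum of $z^{|x|/q}$ over all $K$-fixed words, which is $2Z_q$. Each of the fourteen mixed terms sums to at most
$$2\,(z^{1/4}+z^{3/4})^{(p-1)/q}\le4\rho^sZ_q,\qquad\text{where } \rho=\frac{z^{1/4}+z^{3/4}}{1+z}<1 .$$
So the type $P^K$ contributes at most $\mathcal M_q(2+56\rho^s)^b$ to $\Sigma$. By (11) and (4), $\mathcal M_q=O(n^2)$ for all $q\ge1$. Since $\log n=o(b)$, taking $s$ large proves (12).

Now write $f=f_{u,j}$. We have
$$\sum_\chi\hat f(\chi)^4=2^{-3b}\sum_{w_1+w_2+w_3+w_4=0}\ \prod_{i=1}^4f(w_i).$$
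Expand each $f(w_i)$ as a sum over orbit representatives $x_i=y_i+(u,w_i)$. These words are light, and $y_i\ne0$. A quadruple of type $T$ contributes to the expectation the term
$$\mathbb E\prod_{i=1}^4\big(1_{y_i\in C}-\Pr(y_i\in C)\big).$$
This term has absolute value at most $16|T|^{-m}$. To see this, expand the product, apply (5), and note that $T$ embeds in the product of its projections to the parts of any partition of $[4]$.

We drop the constraint on the $w_i$ and distinguish four cases.

1. *The type is nonstandard.* By Lemma 6, these terms total at most $16$.

2. *The type is standard and has a class of size one.* A standard type is a direct sum over its classes. So, by (5), the events belonging to different classes are independent, and the term is zero.

3. *There are two classes of size two.* Within a class, $y_i\in Gy_{i_J}$. These terms total at most $16\cdot3\,(|G|\Sigma)^2$.

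4. *There is one class of size four.* These terms total at most $16|G|^3\Sigma$.

The cases are exhaustive, because $y_i\neq0$ forces every index into a class. By (12), for large $p$,
$$\mathbb E\sum_\chi\hat f(\chi)^4\le2^{-0.7b}.$$
By Markov's inequality, $\max_\chi|\hat f(\chi)|>2^{-b/10}$ has probability at most $2^{-0.3b}$. There are at most $2^ap=2^{o(b)}$ pairs $(u,j)$, so a union bound finishes the proof. ∎

## 6. Choosing the cosets

*Proof of Proposition 4.* Take $c_0\le1/(4C_2)$. By Lemma 7 with $v=0$ and $j=0$, the code $C$ contains a nonzero light word with probability at most $\frac14+o(1)$. Fix a code $C$ that contains no such word and satisfies the conclusion of Lemma 8.

Put
$$L_0=\Big\lfloor\frac{b}{50\,C_2\,\varepsilon(1+z)^r}\Big\rfloor,\qquad L=2^rL_0 .$$
By (3), $L_0\to\infty$ and $L\le(n/\varepsilon)^2\le2^{2a/C_0}$. Hence, for large $C_0$:

- $2^{-c_2a}\le1/L$ and $L=2^{o(b)}$.
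- There are $u_1,\dots,u_L\in\mathbb F_2^a$ whose pairwise sums are heavy. Indeed, this only requires relative distance greater than $(1+\kappa)\delta$, which is at most $\frac12-\frac{\delta_0}2$ for small $\kappa$. The Gilbert–Varshamov bound supplies $2^{\Omega(a)}$ such words.

Let $e_1,\dots,e_L\in\mathbb F_2^r$ list each vector exactly $L_0$ times. For $i\ne i'$, put
$$j_{ii'}=|e_i+e_{i'}|,\qquad \beta_{ii'}=\beta_{u_i+u_{i'},\,j_{ii'}},\qquad \varepsilon_{ii'}=C_2\,\varepsilon z^{j_{ii'}}+2/L .$$
Then $\varepsilon_{ii'}\le\frac12$. Moreover, for every $i'$,
$$\sum_{i\ne i'}\varepsilon_{ii'}\le C_2\,\varepsilon L_0(1+z)^r+2\le b/40. \tag{13}$$

We will find $w_1,\dots,w_L\in\mathbb F_2^b$ such that $\beta_{ii'}(w_i+w_{i'})=0$ for all $i\ne i'$. The argument is a multipartite form of the greedy construction of independent sets in pseudorandom graphs [AKS].

*A mixing estimate.* Let $S\subseteq\mathbb F_2^b$ have density at least $2^{-b/20}$. Let $f=\beta_{ii'}-\mathbb E\beta_{ii'}$, and put
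$$\psi(w)=\frac1{|S|}\sum_{w'\in S}f(w+w').$$
By Parseval's identity and Lemma 8, the mean of $\psi^2$ is at most $2^{-b/5}2^{b/20}$. So $\psi(w)\le1/L$ for all $w$ outside an exceptional set of density at most $L^22^{-3b/20}$. For every non-exceptional $w$, Lemma 7 gives
$$\#\{w'\in S:\ \beta_{ii'}(w+w')\ne0\}\le\sum_{w'\in S}\beta_{ii'}(w+w')\le\varepsilon_{ii'}|S|. \tag{14}$$

*The greedy choice.* Start with $S_1=\dots=S_L=\mathbb F_2^b$. At step $i$, choose $w_i\in S_i$ that is non-exceptional for every pair $(\beta_{ii'},S_{i'})$ with $i'>i$. Then, for each $i'>i$, delete from $S_{i'}$ all $w'$ with $\beta_{ii'}(w_i+w')\neq0$.

By (14) and (13), every set $S_{i'}$ always has density at least
$$\prod_{i\neq i'}(1-\varepsilon_{ii'})\ge4^{-b/40}=2^{-b/20}.$$
At each step, the exceptional sets have total density at most $L^32^{-3b/20}<2^{-b/20}$. So every step can be carried out.

*The code.* Define
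$$\mathcal C=\bigcup_{i=1}^L\ \big((u_i,w_i)+C\big)\times\{e_i\}\ \subseteq\ \mathbb F_2^{n+r}.$$
Distinct words with the same index $i$ are at distance greater than $d$, by the choice of $C$. Words with indices $i\ne i'$ differ in more than $d-j_{ii'}$ of the first $n$ coordinates and in exactly $j_{ii'}$ of the last $r$. So $\mathcal C$ has minimum distance greater than $d$.

Since $1+z=1/(1-\delta)$, its size satisfies
$$|\mathcal C|\ge L\,2^k=\Omega\Big(b\,|G|\,\sqrt n\;2^{Rn}\big(2(1-\delta)\big)^r\Big).$$

It remains to compare this with $\mathrm{GV}(n+r,d)$. The function $x\mapsto x\,h(d/x)$ has derivative $-\log(1-\delta)$ at $x=n$, and second derivative $O(1/n)$ on $[n,n+r]$. Also $r^2<p^2=O(n)$. Stirling's formula therefore gives
$$\mathrm{GV}(n+r,d)=\Theta\Big(\sqrt n\;2^{Rn}\big(2(1-\delta)\big)^r\Big).$$
Finally, $b|G|\ge\frac\kappa4\,\nu p\ell=\frac\kappa4\,n\ell=\Omega(np)$. ∎

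## 7. Proof of Theorem 1

**(a)** Denote the given length by $n'$. We may assume that $n'$ is large, since the Gilbert–Varshamov bound covers bounded lengths after decreasing $c$. We apply Proposition 4 with $\delta_0/2$ in place of $\delta_0$.

Let $c_3>0$ be a small constant, and choose an admissible prime $p\in[c_3n'^{1/3},\,2c_3n'^{1/3}]$. Write $n'=p\nu+r$ with $0\le r<p$, and put
$$a=\Big\lceil\frac{\nu}{(1+\kappa)\ell}\Big\rceil,\qquad b=\nu-a\ell .$$
Then (2) holds for large $n'$, and
$$a\ge \frac{n'}{4p^2}\ge \frac{p}{32c_3^3}.$$
Choose a multiple $k$ of $p-1$ such that $c_02^{-2p}\le\varepsilon\le c_02^{-p}$. Then $\log(n/\varepsilon)\le3p$, so (3) holds if $c_3$ is small enough. Proposition 4 gives a gain of order $np$, which is of order $n'^{4/3}$.

**(b)** Choose $\delta_0$ with $\delta_0<\delta_*<\frac12-\delta_0$. For each large admissible prime $p$, put
$$a=\lceil3C_0\log p\rceil,\qquad b=\lfloor\kappa a\ell\rfloor,\qquad r=0 .$$
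Then $n=\Theta(p^2\log p)$.

Let $k$ be a multiple of $p-1$ within $p$ of $(1-h(\delta_*))n$. For $d/n$ near $\delta_*$, increasing $d$ by one multiplies $\varepsilon$ by a factor that is bounded above and bounded below by a constant greater than $1$. So there is $d=\delta_*n+O(p)$ for which $\varepsilon\le c_0$ and $\varepsilon=\Omega(1)$.

For this $d$ we have $\log(n/\varepsilon)\le3\log p$, so (2) and (3) hold. Proposition 4 gives a gain of order $np$, which is of order $n^{3/2}/\sqrt{\log n}$. ∎

The greedy step of Section 6 uses nonlinearity in an essential way. We do not know whether linear codes can exceed the Gilbert–Varshamov bound by a superlinear factor.
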